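# Caching with Arbitrary Sizes, Costs and Request Correlations: An Approximation Scheme for the Optimal Online Policy

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the law of the requests to a cache is known, the natural benchmark is the best online policy for that law. The best published efficient approximation of this benchmark is a factor of 2, and it requires equal page sizes and equal loading costs. We show that the benchmark can be approximated within $1+\varepsilon$ in quasi-polynomial time. Sizes and costs may be arbitrary quasi-polynomially bounded integers, and requests may come from any process that can be simulated. The guarantee is against the true integral online optimum, with no extra cache space and no additive term. Our starting point is an idea from queueing: once capacity has a price, each job faces its own stochastic ski-rental problem. We prove that a good response to *any* prices has a polylogarithmic description. Hence some near-optimal policy stays within a short menu of cache configurations, which we can list online and optimize over.

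## 1 Introduction

Caches hold files of different sizes and retrieval costs, and their traffic is often predictable in distribution. The best online policy for a known distribution solves a dynamic program over all cache contents and all request histories. Starting with Karlin, Phillips and Raghavan [1], a line of work has asked how closely an efficient algorithm can approach this policy.

Two approaches have been developed. The first compares cached pages by which is likely to be requested first. It yields a factor of 4 [2], improved to 2 in [3], and the factor 2 is tight for some algorithms of this type [4]. These results need unit sizes and unit costs. The second approach rounds a linear program. It covers unequal costs, but needs independent requests or an explicit list of scenarios [5, 6]. For correlated requests with general sizes and costs, the best published guarantee we know is the worst-case ratio $O(\log k)$, where $k$ is the cache size [7].

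A small example shows what a near-optimal policy must take into account. Suppose that cache space is rented and that evicting a page costs 1. Keeping the page today costs 0.1. Tomorrow it is requested with probability $1/2$, and otherwise it will stay unused while accumulating rent 4. Its expected remaining rent is 2.1, which suggests evicting now. Yet waiting one day and evicting only if necessary costs 0.6. Gocmen, Lykouris, Sinha and Weng [8] capture this option to act later with a Markovian ski-rental index, which is asymptotically optimal in their queueing model.

Caching is harder in two respects. The right price changes with the history. Moreover, one large page can displace many small ones, so a fluid relaxation need not be accurate. We therefore ask:

> *Can the optimal online caching policy be approximated arbitrarily well, for general sizes, costs and correlations?*

### 1.1 Methodological contributions

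**Model.** We study general caching, with access to the requests' law only through a simulator. Special cases include weighted paging, the bit and fault models, and Markov paging.

**Algorithm.** We do not compute the right prices. We enumerate short descriptions of prices on sampled futures. Each description gives a ski-rental index, and hence a batch of pages to evict. Combining few batches gives a *menu* of configurations at each step. Optimizing over the menus yields a $(1+\varepsilon)$-approximation in quasi-polynomial time (Theorem 1).

The running time is not polynomial. A polynomial-time scheme would give one for offline general caching, where the best results we know are a polynomial-time 4-approximation [9] and a quasi-polynomial scheme [10].

**Analysis.** The proof has four components.

1. A marking algorithm gives a crude imitation of the optimal policy with a short description (Lemma 1).
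2. Where the two differ in few pages, the menu lists the differences. Where they differ in many, spare capacity is cheap (Lemma 2).
3. With spare capacity, a mixture of few ski-rental responses can replace the optimal policy (Lemmas 4 and 5). This is the main step.
4. One can optimize online over any sequence of menus (Lemma 3).

### 1.2 Related work

**Stochastic caching.** The closest results are [1–6]. Chawla and Christou [11] obtain a constant ratio for stochastic weighted caching, given perfect predictions of next-request times. Coester and Tudose [12] study metrical task systems with Markov requests. We use no predictions, and our running time does not depend on the number of states of the request process.

**Prices and ski-rental.** From [8] we take the reduction of a shared capacity to separate ski-rental problems, and the index that accounts for buying later. There the price is a single number from a fluid dual. Here prices are stochastic processes, and the index serves to compress an unknown optimal policy.

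**Techniques.** We use marking [13], sparse sampling [14], multiplicative weights [15], and random shifting of scales. Lemma 3 draws on nested simulation [16], on-the-fly gradient methods for multistage problems [17, 18], iteration on residual flow problems [19], online embeddings [20, 21], and the $k$-server theorem of [22].

## 2 Model

**Pages and requests.** There are $n$ pages. Page $p$ has an integer cost $w_p\in[1,U]$ and an integer size $s_p\in[1,U]$, with $s_p\le k$. At each step $t=1,\dots,T$ an observation arrives and determines the request $\sigma_t$. The observations have an arbitrary joint law. A *simulator* draws the next observation given any history.

**Objective.** The cache starts empty. After step $t$ it must contain $\sigma_t$ and have total size at most $k$. Loading $p$ costs $w_p$. An online policy may use the past, the law and private randomness. Let $\mathrm{OPT}\ge1$ be the least expected cost of such a policy.

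**Normalization.** Insert $n$ idle steps before each request, and announce the request at the first of them. Append $n$ idle steps, after which the cache must be empty. This does not change $\mathrm{OPT}$, and we let $T$ denote the new horizon. Loads can be postponed and evictions spread over idle steps. Hence some optimal deterministic policy loads only requested pages and moves at most one page per step.

**Notation.** A *hole* is a page outside the cache. We write $w(\cdot)$ and $s(\cdot)$ for total cost and total size. Let $X_t$ be the holes of the above optimal policy. Every page is a hole at steps $0$ and $T$, so the cost of this policy, and likewise of any other, is
$$\sum_t w(X_t\setminus X_{t-1})=\tfrac12\sum_t w(X_t\triangle X_{t-1}).$$
We write $e(X)$ for the number of evictions. A page *survives* from step $t'$ to step $t$ if it is not requested in $(t',t]$. All constants in $O(\cdot)$ are absolute.

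## 3 Ski-Rental Indices, Menus, and the Algorithm

### 3.1 Intuition: ski-rental at given prices

Suppose that a cached page pays rent $\varepsilon$ at certain random times, called *ticks*, until it is next requested. Evicting it costs $\kappa=1+\varepsilon$ and ends the rent. The cost $Q_i$ of waiting at tick $i$ satisfies
$$Q_i=\mathbb E\big[\mathbf 1\{\text{the page survives to tick }i+1\}\,(\varepsilon+\min\{\kappa,Q_{i+1}\})\mid\text{history}\big].$$
This is the recursion of [8], and one should evict when $Q_i>\kappa$.

A good rule seldom pays rent for long, so constant lookahead in ticks suffices. All pages share the same ticks. Consequently, the tick times on polylogarithmically many sampled futures determine the indices of all pages.

### 3.2 The menus

Assume that $1/\varepsilon\ge6$ is an integer. With $C$ a large absolute integer, set
$$\ell=\lceil\log_2(2nTU)\rceil,\quad \phi=\varepsilon/\ell,\quad \eta=2^{-1/\varepsilon}\phi^2/16,\quad h=4\varepsilon^{-3},\quad m=(\ell/\varepsilon)^C,$$
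$$\Gamma=\eta^{-2},\qquad P=\eta^{-6},\qquad K=\eta^{-14},\qquad a_*=\eta^{-21}.$$
Partition the pages into $O(\ell^2/(\varepsilon\eta))$ *classes*. Within a class, costs differ by a factor of at most $1+\varepsilon$ and sizes by a factor of at most $1+\eta$. The following objects are built separately for each class.

**Public randomness.** At step 0, draw a uniformly random order $\pi$ of the pages and independent uniform *colors* $\chi(p)\in\{1,\dots,K\}$.

At each step and for each color, draw a *sample tree* of depth $h$ whose root holds the current history. A node of depth less than $h$, holding a history up to step $t'$, draws $m$ independent continuations up to step $T$. It has one child for each continuation and each $t''\in[t',T]$. That child holds the continuation cut at $t''$.

**Marking sets.** For $\theta'\le\theta$, list the pages not requested in steps $\theta,\dots,t$. The *first part* of the list consists of those not requested in $\theta',\dots,t$, and the *second part* of the others. Each part is ordered by $\pi$. A *marking set* at step $t$ is a prefix of such a list.

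**Batches.** A *labeling* of a sample tree starts at the root. At a node of step $t'$, it gives each continuation one of two labels.

- A next tick $t''$. The labeling then proceeds to the corresponding child. The continuation contributes
$$\mathbf 1\{p\text{ survives from }t'\text{ to }t''\}\,\big(\varepsilon+\min\{\kappa,\hat Q_{\rm child}(p)\}\big).$$
- An end step $t_1$, with a marking set $Y$ of the continuation at step $t_1$. The continuation contributes
$$\kappa\,\mathbf 1\{p\in Y\text{ and }p\text{ survives from }t'\text{ to }t_1-1\}.$$

The index $\hat Q(p)$ at the node is the average of the $m$ contributions, and it is 0 at depth $h$. A labeling and a cutoff $\bar p\le n$ define the *batch*
$$\{p\ne\sigma_t:\ p\le\bar p,\ \hat Q_{\rm root}(p)\ge\kappa+\varepsilon^2\}.$$

**Menus.** The *class menu* at step $t$ has two kinds of entries.

- **(M1)** A marking set at step $t$, with at most $2^{1/\varepsilon+2}a_*$ pages added or removed.
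- **(M2)** The survivors of a marking set from some step $t_0\le t$, together with, for each color $r$, the color-$r$ survivors of at most $P$ batches from color-$r$ trees of steps up to $t$.

The *menu* $F_t$ consists of the unions of one entry per class that are feasible hole sets at step $t$. It always contains the set of all pages other than $\sigma_t$.

A batch takes $O(m^h\ell)$ bits to describe. Therefore $F_t$ can be listed in time $\exp\big((\ell/\varepsilon)^{O(1/\varepsilon^3)}\big)$.

### 3.3 The algorithm and its guarantee

**Algorithm 1.** At each step $t$:

1. Observe the request and draw the sample trees.
2. List the menu $F_t$.
3. Choose the holes from $F_t$ by the algorithm of Lemma 3, using the distance $w(\cdot\triangle\cdot)$.

**Theorem 1.** *For every request process, Algorithm 1 has expected cost at most $(1+O(\varepsilon))\,\mathrm{OPT}$. It uses*
$$\exp\Big(\big(\varepsilon^{-1}\log(2nTU)\big)^{O(1/\varepsilon^3)}\Big)$$
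*arithmetic operations and simulator calls.*

## 4 Analysis

Sections 4.1, 4.3 and 4.4 concern a single class, and $X$ there denotes the optimal policy restricted to it. The policies constructed in these sections may depend on $X$. Only their existence matters.

### 4.1 A reference policy with a short description

**Lemma 1.** *There is an online sequence of marking sets $Y_t$, with $Y_0$ and $Y_T$ equal to the whole class, that depends only on the observations, $X$ and $\pi$. With $M_t=|X_t\setminus Y_t|$, it satisfies:*

1. *$s(Y_t)\ge s(X_t)$ and $M_t/2\le|Y_t\setminus X_t|\le2M_t+2$.*
2. *In one step, $Y$ changes by at most 6 pages and $M$ by at most 7. Moreover, $M$ increases only when $X$ moves.*
3. *$\mathbb E\,e(Y)=O(\ell)\,\mathbb E\,e(X)$.*

The proof adapts the usual analysis of marking and is in Appendix A.1.

### 4.2 Proof of Theorem 1

The theorem rests on two lemmas. The first says that the menus lose little.

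**Lemma 2.** *For each class there is an online sequence $W_t$ of entries of the class menu such that $\sigma_t\notin W_t$, $s(W_t)\ge s(X_t)$, and*
$$\mathbb E\,e(W)\le(1+O(\varepsilon))\,\mathbb E\,e(X).$$

The second says that we can optimize over menus.

**Lemma 3.** *Suppose that at most $N$ points of a metric space are revealed online, with nonzero distances in $[1,\Delta]$. A start point $z_0$ is given, and step $t$ presents a nonempty set $F_t$ of revealed points. A policy picks $z_t\in F_t$ and pays $\sum_td(z_{t-1},z_t)$.*

*Given a simulator for this process, there is an online algorithm whose expected cost is at most $1+2\varepsilon$ times that of any online policy, plus $\varepsilon$. It uses $\exp\big((\varepsilon^{-1}\log(2NT\Delta))^{O(1)}\big)$ operations and simulator calls.*

Section 4.3 proves Lemma 2, and Appendix A.3 proves Lemma 3.

*Proof of Theorem 1.* Take the union over classes of the sequences in Lemma 2. It omits $\sigma_t$ and has size at least $s(X_t)$, so it lies in $F_t$. Costs within a class differ by a factor of at most $1+\varepsilon$. The union therefore has expected cost $(1+O(\varepsilon))\mathrm{OPT}$.

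The process of observations, public randomness and menus can be simulated within the stated time. Apply Lemma 3 to it, with $\Delta=nU$ and $\log N=(\ell/\varepsilon)^{O(1/\varepsilon^3)}$. Distance travelled is twice the caching cost, and $\mathrm{OPT}\ge1$ absorbs the additive term. ∎

### 4.3 Near-optimality of the menus (Lemma 2)

We will cut time into *windows* $[t_0,t_1)$. Their endpoints are stopping times determined by the observations, $X$, $Y$ and a private random shift.

A *plan* for a window starts with holes $Y_{t_0}$. It evicts pages online during the window and keeps every hole until that page is requested. The cost of a plan $V$ is its number of evictions plus the *settlement* $|Y_{t_1}\setminus V_{t_1-1}|$.

In the next lemma and in Section 4.4, we condition on the observations, $X$, $\pi$ and the shift up to step $t_0$.

**Lemma 4.** *Let $V^0,V^1$ be plans determined by the observations, $X$ and $Y$. Suppose each always costs at most $H$, where $H\ge a_*$ is an integer known at $t_0$. Put*
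$$D_t=(1-\phi)|V^0_t|+\phi|V^1_t|,\qquad c=\mathbb E\big[(1-\phi)\,\mathrm{cost}(V^0)+\phi\,\mathrm{cost}(V^1)\big].$$
*There is a plan $W$ of expected cost at most $(1+O(\varepsilon))c+O(\eta H)$ with the following property. With probability $1-O(\eta)$, throughout the window, $W_t$ is of type (M2) and $|W_t|\ge D_t-\eta H$.*

*Proof of Lemma 2.* **Windows.** Draw the shift $i_0$ uniformly from $\{0,\dots,1/\varepsilon-1\}$. For $j\ge1$, set $a_j=a_*2^{i_0+(j-1)/\varepsilon}$.

Start in mode 0. From mode $j$, move up when $M_t\ge2a_{j+1}$. If $j\ge1$, move down when $M_t\le a_j$. Every change of mode starts a new window. In mode $j\ge1$, also start a new window once $X$ and $Y$ together have made $a_{j+1}/\phi$ evictions after step $t_0$.

By Lemma 1(2), $a_j<M_t<2a_{j+1}$ throughout a window of mode $j\ge1$. Since $M_0=M_T=0$, the first and last windows have mode 0.

Let $\Sigma$ be the sum of $M_t$ over all window boundaries. We claim that
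$$\mathbb E\,\Sigma=O(\varepsilon)\,\mathbb E\,e(X).\tag{1}$$

A change between modes $j-1$ and $j$ contributes $O(a_j)$. The number of such changes is at most twice the number of upcrossings of $[a_j,2a_j]$ by $M$. The intervals $[a_*2^i,a_*2^{i+1}]$ have disjoint interiors, and each is used with probability $\varepsilon$. The total increase of $M$ is $O(e(X))$. Mode changes thus contribute $O(\varepsilon)\,\mathbb E\,e(X)$ in expectation.

The remaining boundaries contribute at most $2\phi(e(X)+e(Y))$. Lemma 1(3) now gives (1).

**Mode 0.** Set $W_t=X_t$. This is of type (M1), since $|X_t\triangle Y_t|\le3M_t+2$ and $M_t<2a_1$.

**Mode $j\ge1$.** Let $V^0$ evict whatever is needed to contain $X_t$. Let $V^1$ do the same for $X_t\cup Y_t$. Each costs at most
$$M_{t_0}+2(a_{j+1}/\phi+6)\le H:=4a_{j+1}/\phi.$$
By Lemma 1(1),
$$D_t\ge|X_t|+\phi a_j/2=|X_t|+2\eta H.$$

Follow the plan of Lemma 4 as long as its two conclusions hold. During that time, $|W_t|\ge|X_t|+\eta H$. Also $|X_t\setminus W_t|\le H$, because $W_t$ contains the survivors of $Y_{t_0}$ and $V^0$ makes at most $H$ evictions. Hence
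$$|W_t\setminus X_t|\ge(1+\eta)|X_t\setminus W_t|,$$
which implies $s(W_t)\ge s(X_t)$.

If either conclusion fails, switch to $Y_t$ for the rest of the window. This happens with probability $O(\eta)$. The extra cost is at most the number of evictions of $Y$ in $(t_0,t_1]$, which is at most $H$.

**Total cost.** We may charge each boundary as if $W$ passed through $Y$ there. In a window, both $V^0$ and the mode-0 rule cost at most
$$M_{t_0}+(\text{evictions of }X\text{ in }(t_0,t_1])+2M_{t_1}+2.$$
The last two terms are absent in the final window. For $V^1$, add the evictions of $Y$ in the window. Finally, $\eta H=\phi a_j/4\le M_{t_0}$, and $M_t\ge1$ at every boundary. Summing over windows,
$$\mathbb E\,e(W)\le(1+O(\varepsilon))\,\mathbb E\big[e(X)+\phi\,e(Y)+O(\Sigma)\big].$$
Equation (1) and Lemma 1(3) complete the proof. ∎

### 4.4 Technical crux: replacing a plan by few ski-rental responses (Lemma 4)

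We first respond to one price process, and then mix $K$ responses. Let $\mathcal G_t$ be a history that contains the observations, $X$, $\pi$, the shift, and possibly the random bits of other online procedures. It contains neither the colors $\chi$ nor the trees of color $r$.

**Lemma 5.** *Let $\gamma_t\ge0$ be $\mathcal G_t$-measurable and zero outside the window. Suppose $\mathbb E[\sum_{t'\ge t}\gamma_{t'}\mid\mathcal G_t]\le\Gamma$ for all $t$. Then there is a plan $W^r$, with at most $\eta^{-3}H$ evictions, such that*
$$\mathbb E\Big[\mathrm{cost}(W^r)+\sum_t\gamma_t\,(D_t-|W^r_t|)\Big]\le(1+O(\varepsilon))c+2\eta H.\tag{2}$$
*With probability at least $1-\eta/K$, its evictions are given by at most $P$ batches from trees of color $r$.*

*Proof.* **Ticks and jobs.** Tick $i\ge1$ occurs at the first step $\tau_i$ at which the cumulative price reaches $i\varepsilon$. Several ticks may share a step.

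A *job* is a page together with a maximal run of steps of the window in which it is not requested. We exclude the initial runs of the pages of $Y_{t_0}$, which are free holes. A job is *due* if it includes step $t_1-1$ and its page lies in $Y_{t_1}$. Up to a term common to all plans, the cost of a plan is the number of jobs that are evicted or due.

For a plan that evicts only at ticks, define the *tick cost* $\mathcal C$ as follows. A job pays $\kappa$ if it is evicted or due. It also pays $\varepsilon$ whenever it passes from one tick to the next without having been evicted. The cost of waiting at tick $i$ and then acting optimally is
$$Q_i(p)=\mathbb E\big[\mathbf 1_{S}\,(\varepsilon+\min\{\kappa,Q_{i+1}(p)\})+\kappa\mathbf 1_{S'}\mid\mathcal G_{\tau_i}\big].\tag{3}$$
Here $S$ is the event that tick $i+1$ exists and $p$ survives to it. The event $S'$ is that tick $i$ is the last tick, $p$ survives to $t_1-1$, and $p\in Y_{t_1}$.

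**The plan.** Appendix A.2 labels the color-$r$ trees online so that, with probability at least $1-\eta/K$,
$$|\hat Q_i(p)-Q_i(p)|\le\varepsilon^2\quad\text{for all }p\text{ and all ticks }i\le P.\tag{4}$$
If (4) fails for some value, replace that value by $Q_i(p)$.

At tick $i$, evict the waiting jobs with $\hat Q_i(p)\ge\kappa+\varepsilon^2$, in order of page number. *Stop* evicting for good after $\eta^{-3}H$ evictions, or when tick $P+1$ occurs. On the event (4), this plan uses at most $P$ batches.

**Reduction to tick costs.** Let $V$ equal $V^1$ with probability $\phi$ and $V^0$ otherwise, using an independent coin. Let $\tilde V$ delay each eviction of $V$ to the first tick at or after it, omitting the eviction if the job has ended by then. Define
$$\mathcal L(V)=\mathrm{cost}(V)-\sum_t\gamma_t|V_t|.$$

Consider a job whose last tick is $i'$. Evicting it at tick $i$ creates a hole over steps of total price at least $(i'-i)\varepsilon$. An eviction that is delayed to tick $i$ originally covered price at most $(i'-i+2)\varepsilon$. An omitted eviction covered at most $\varepsilon$. Therefore, for a common random quantity $R$,
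$$\mathcal L(W^r)\le R+\mathcal C(W^r)-\varepsilon\,e(W^r),\qquad \mathcal L(V)\ge R+\mathcal C(\tilde V)-3\varepsilon\,\mathrm{cost}(V).\tag{5}$$

**Comparing tick costs.** Telescope (3) along a job. The expected tick cost of any rule equals the optimal cost plus its expected *regret*. The regret is $(Q_i-\kappa)^+$ at each tick where the rule waits, and $(\kappa-Q_i)^+$ at the tick where it evicts.

Our rule has no regret when it evicts. Its waiting regret before $\tilde V$ evicts the job is also incurred by $\tilde V$. It remains to bound its regret from the tick at which $\tilde V$ evicts onward.

Before the stop, each wait has regret at most $2\varepsilon^2$. Let $\nu$ be the conditional expected number of remaining waits if the rule never stopped, using exact indices after tick $P$. That rule's expected remaining cost is at least $\varepsilon(\nu-1)$ and at most $\kappa+2\varepsilon^2\nu$. Hence $\nu\le3/\varepsilon$, and the expected regret is at most $6\varepsilon$ per eviction of $\tilde V$.

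After the stop, the conditional expected regret of a job from any tick onward is at most its expected remaining rent plus $\kappa$. This is at most $\Gamma+\kappa\le2\Gamma$. Since $\tilde V$ evicts at most $H$ jobs,
$$\mathbb E\,\mathcal C(W^r)\le\mathbb E\,\mathcal C(\tilde V)+6\varepsilon c+2\Gamma H\Pr(\text{stop}).$$

By Markov's inequality, tick $P+1$ occurs with probability at most $\Gamma/(\varepsilon P)\le\eta^3$. This contributes at most $2\eta H$. Reaching the eviction limit contributes at most $\varepsilon\,\mathbb E\,e(W^r)$, because $2\Gamma\le\varepsilon\eta^{-3}$.

Substituting into (5) gives $\mathbb E\,\mathcal L(W^r)\le\mathbb E\,\mathcal L(V)+9\varepsilon c+2\eta H$. Averaging over the coin yields (2). ∎

*Proof of Lemma 4.* We construct $W^1,\dots,W^K$ in turn. Let $g^r_t=D_t-|W^r_t|$. Every plan contains the survivors of $Y_{t_0}$, so $g^r_t\in[-\eta^{-3}H,H]$.

On each sample path, run multiplicative weights over the steps of the window and one dummy index whose gain is always 0. This gives probability vectors $q^r$, each depending only on $g^1,\dots,g^{r-1}$. The standard regret bound [15] states that
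$$Z:=\max\Big\{0,\ \max_t\frac1K\sum_rg^r_t\Big\}\le\frac1K\sum_r\sum_tq^r_tg^r_t+2\eta^{-3}H\sqrt{\frac{\ln(T+1)}K}.\tag{6}$$
The last term is at most $\eta^3H$.

For round $r$, let $\mathcal G_t$ include all randomness used by the earlier rounds up to step $t$. Set $\gamma^r_t=\Gamma\,\mathbb E[q^r_t\mid\mathcal G_t]$. These prices satisfy the hypothesis of Lemma 5, which supplies $W^r$.

Given $\mathcal G_t$, the set $W^r_t$ is independent of $q^r_t$. Thus $\mathbb E\sum_t\gamma^r_tg^r_t=\Gamma\,\mathbb E\sum_tq^r_tg^r_t$. Averaging (2) over $r$ and applying (6),
$$\frac1K\sum_r\mathbb E\,\mathrm{cost}(W^r)+\Gamma\,\mathbb EZ\le(1+O(\varepsilon))c+3\eta H.\tag{7}$$
The right side is $O(H)$, so $\Pr(Z>\eta H/2)=O(\eta)$.

Now let each page $p$ follow the plan $W^{\chi(p)}$, and call the result $W$. The colors are independent of the $K$ plans, so (7) bounds the expected cost of $W$.

At any step, at most $K\eta^{-3}H$ pages are holes in some of the plans but not in all. By Hoeffding's inequality,
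$$\Pr\Big(|W_t|<\frac1K\sum_r|W^r_t|-\frac{\eta H}2\Big)\le\exp(-\eta^{19}H/2)\le\frac\eta T.$$
A union bound over steps gives $|W_t|\ge D_t-\eta H$ throughout, with probability $1-O(\eta)$. Finally, with probability at least $1-\eta$ every round uses at most $P$ batches, and then every $W_t$ is of type (M2). ∎

## 5 Conclusion

The optimal online policy for general caching can be approximated arbitrarily well in quasi-polynomial time, whatever the correlations among requests. The ski-rental index enters as a compression device. It lets a few sampled tick times specify a large set of evictions, so that classes of very different sizes can be coordinated through a short menu.

Two questions remain. Can the running time be made polynomial? This would require a polynomial-time scheme for the offline problem. And for general caching with stationary Markov requests, can the work per request be made independent of the horizon?

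## References

1. A. Karlin, S. Phillips, P. Raghavan. Markov paging. *SIAM J. Comput.*, 2000.
2. C. Lund, S. Phillips, N. Reingold. Paging against a distribution and IP networking. *JCSS*, 1999.
3. C. Pabbaraju, A. Vakilian. New and improved bounds for Markov paging. *ICALP*, 2025.
4. A. Vakilian. Tight lower bounds for distributional paging. arXiv:2610.40824.
5. S. Dehghani, S. Ehsani, M. Hajiaghayi, V. Liaghat, S. Seddighin. Stochastic k-server: How should Uber work? arXiv:1705.05755.
6. Y. Fairstein, J. Naor, T. Tsachor. Distributional online weighted paging with limited horizon. *APPROX*, 2024.
7. A. Adamaszek, A. Czumaj, M. Englert, H. Räcke. An O(log k)-competitive algorithm for generalized caching. *SODA*, 2012.
8. C. Gocmen, T. Lykouris, D. Sinha, W. Weng. Scheduling in queueing systems with uncertain and evolving holding costs. arXiv:2505.21331.
9. A. Bar-Noy, R. Bar-Yehuda, A. Freund, J. Naor, B. Schieber. A unified approach to approximating resource allocation and scheduling. *JACM*, 2001.
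10. W. Höhn, J. Mestre, A. Wiese. How unsplittable-flow-covering helps scheduling with job-dependent cost functions. *Algorithmica*, 2018.
11. S. Chawla, D. Christou. Stochastic weighted caching with per-request predictions. arXiv:2610.16045.
12. C. Coester, A. Tudose. Markov metrical task systems. arXiv:2611.37867.
13. A. Fiat, R. Karp, M. Luby, L. McGeoch, D. Sleator, N. Young. Competitive paging algorithms. *J. Algorithms*, 1991.
14. M. Kearns, Y. Mansour, A. Ng. A sparse sampling algorithm for near-optimal planning in large Markov decision processes. *Machine Learning*, 2002.
15. S. Arora, E. Hazan, S. Kale. The multiplicative weights update method. *Theory of Computing*, 2012.
16. Y. Chen, D. Goldberg. Beating the curse of dimensionality in options pricing and optimal stopping. arXiv:1807.02227.
17. S. Cetin, Y. Chen, D. Goldberg, Y. Zhang. Online stochastic packing with general correlations. Preprint, 2025.
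18. J. Zhang, P. Jaillet. Efficient online mirror descent stochastic approximation for multi-stage stochastic programming. Preprint, 2025.
19. J. Sherman. Generalized preconditioning and undirected minimum-cost flow. *SODA*, 2017.
20. Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. *FOCS*, 1996.
21. P. Indyk, A. Magen, A. Sidiropoulos, A. Zouzias. Online embeddings. *APPROX*, 2010.
22. S. Bubeck, M. Cohen, J. Lee, Y. T. Lee, A. Mądry. k-server via multiscale entropic regularization. *STOC*, 2018.

## A Additional Proofs

### A.1 Proof of Lemma 1 (Section 4.1)

Scale the sizes of the class into $[1,2]$, and start with $\theta'=\theta=1$. If the list at step $t$ has total size below $s(X_t)$, begin a new *phase* by setting $(\theta',\theta)\leftarrow(\theta,t)$. Let $Y_t$ be the shortest prefix of the list with size at least $s(X_t)$. It exists because $\sigma_t\notin X_t$. We have $s(X_t)\le s(Y_t)<s(X_t)+2$, which gives (1).

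For (2), note that $Y_t$ and $Y_{t-1}\setminus\{\sigma_t\}$ are nested. Within a phase, they are prefixes of the same list. At the start of a phase, $Y_t$ contains the whole first part, which contains $Y_{t-1}\setminus\{\sigma_t\}$. Their sizes differ by less than 6. If $X$ does not move, then $Y_t$ is the larger set and $M$ cannot increase.

For (3), $Y$ evicts only when $X$ moves or when one of its own holes is requested. It evicts at most 5 pages each time. Fix a phase other than the first. Let $\mu$ count the moves of $X$ from the start of the previous phase to the start of the next, inclusive.

Let $A$ be the first part at the phase's initial step $\theta$. Every page of $X_\theta\setminus A$ was requested in steps $\theta',\dots,\theta$ and then evicted. Hence $|X_\theta\setminus A|\le\mu$. Since $s(A)<s(X_\theta)$, it follows that $\mu\ge1$ and $|A\setminus X_\theta|\le2\mu$. So at most $3\mu$ pages of $A$ are requested during the phase.

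Consequently, $s(X_t)$ exceeds the size of the first part by at most $10\mu$, and $Y_t$ holds at most $10\mu$ pages of the second part. The phases and the two parts, as sets, do not depend on $\pi$. A request to the second part, when that part has $u$ pages, therefore hits $Y$ with probability at most $10\mu/u$. Each such request lowers $u$ by one.

The phase thus causes $O(\mu\ell)$ evictions in expectation. The first phase has no second part and starts with $A=X_0$, so it causes $O(\mu)$. Each move of $X$ is counted in $O(1)$ phases. ∎

### A.2 Accuracy of the sampled indices (Equation (4))

Let $Q^{(0)}=0$. Define $Q^{(d)}_i$ by (3), with $Q^{(d-1)}_{i+1}$ on the right side. Then $Q^{(h)}_i\le\min\{Q_i,\kappa+\varepsilon\}$.

Follow the optimal rule for the truncated problem, and evict at tick $i+h$ if still waiting. On that event the rule has paid rent $\varepsilon h$, so the event has probability at most $(\kappa+\varepsilon)/(\varepsilon h)$. Therefore
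$$0\le Q_i-Q^{(h)}_i\le\frac{\kappa(\kappa+\varepsilon)}{\varepsilon h}\le\frac{\varepsilon^2}2.$$

At tick $i$, label the color-$r$ tree of step $\tau_i$ as follows. Extend each sampled continuation to a continuation of the history $\mathcal G$, by running the online procedures in $\mathcal G$ with fresh private bits. Label it with its next tick or, if there is none, with $(t_1,Y_{t_1})$. Recurse at the selected children. The extended continuations of a node are independent and have the correct conditional law.

At each visited node, form the $m$ contributions using the exact truncated values of the children. They are independent, lie in $[0,2]$, and have the node's truncated value as their mean. By Hoeffding's inequality, their average errs by more than $\varepsilon^2/(2h)$ with probability at most $2\exp(-m\varepsilon^4/(8h^2))$.

There are at most $nPm^h$ choices of page, tick and internal node. For $C$ large, the total failure probability is at most $\eta/K$. Otherwise errors at most add over the $h$ levels, so $|\hat Q_i-Q^{(h)}_i|\le\varepsilon^2/2$. ∎

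### A.3 Proof of Lemma 3 (Section 4.2)

We solve a transport problem. At step $t$ we observe demands $b_t(z)\in\mathbb R$ at the revealed points, with $\sum_zb_t(z)\le0$. We then ship amounts $y_t(z,z')\ge0$ between revealed points. The total cost is $\|y\|=\sum d(z,z')\,y_t(z,z')$.

Let $c_t(z)$ be the net amount received by $z$ up to step $t$. We require $c_t\ge b_t$. Let $\mathrm{on}(b)$ be the infimum of the expected cost over online solutions. Let $\mathrm{off}(b)$ be the expected cost of the best solution in hindsight. Fix $\delta\in(0,1)$.

**Lemma 6.** *Any online solution can be converted online, at no extra cost, into one that ships into a point only to raise it to its current demand. In particular, $c_t(z)\le\max\{0,b_1(z),\dots,b_t(z)\}$.*

*Proof.* Let $\hat c$ be the given solution. At step $t$, take an optimal transport from $c_{t-1}$ to $\hat c_t$ that ships directly from points of excess to points of deficit. Execute just enough of it to raise each violated point to $b_t$. Sources stay at or above $\hat c_t\ge b_t$. The transport distance to $\hat c_t$ falls by at least the amount paid. ∎

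We use the following consequence of [22].

**Fact 1.** *On every metric space with $N'$ points, and for any number of servers up to $N'$, some randomized online server algorithm has expected cost at most $O(\log^3N')$ times the offline optimum, plus a constant independent of the request sequence.*

**Lemma 7.** *If $|b_t(z)|\le\beta$ always, for an integer $\beta\ge1$, then $\mathrm{on}(b)\le\Lambda\,\mathrm{off}(b)+\delta$. Here $\Lambda=(\log(2NT\Delta\beta/\delta))^{O(1)}$.*

*Proof.* **A fixed metric.** Assume $N\ge2$. For each $i\in\{0,\dots,\lfloor\log_2\Delta\rfloor\}$, every point draws on arrival an exponential radius of mean $2^{i-1}/\ln(N\Delta)$, truncated at $2^{i-1}$. The $i$-th label of $z$ is the arrival number of the first point whose open ball contains $z$. Give label vectors the distance
$$\hat d=\sum_i2^{i+1}\mathbf 1\{\text{the }i\text{-th labels differ}\}.$$

Equal $i$-th labels imply $d<2^i$, so $\hat d\ge d$. By memorylessness, the $i$-th labels differ with probability at most $2^{1-i}d\ln(N\Delta)+1/\Delta$. Hence $\mathbb E\,\hat d=O(\log^2(N\Delta))\,d$.

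The label space is fixed, has $\hat N\le N^{1+\log_2\Delta}$ points, and has diameter at most $4\Delta$. Give demand 0 to label vectors not yet in use. By Lemma 6, an online solution there need never touch them, so it pulls back at no extra cost.

**Integer servers.** Let $u=\lceil8T\hat N\Delta/\delta\rceil$. Place $\beta u$ servers at each point, and demand $\lfloor u(b_t(z)+\beta)\rfloor$ servers at $z$. By integrality of minimum-cost flows, the hindsight cost is at most $u$ times the transport cost. Conversely, a server solution divided by $u$ misses each demand by less than $1/u$. Repairing this at each step, and undoing the repair at the next, costs at most $\delta$ in total.

Replace each point by $2\beta u$ twins at mutual distance $\varsigma$. A demand for $j$ servers now asks that the first $j$ twins be covered. Thus each step requests a set of points. The hindsight cost grows by an amount that vanishes as $\varsigma\to0$.

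**Removing the additive constant.** Append the initial configuration as a last set, which at most doubles the hindsight cost. Concatenate $R$ independent copies of the resulting random sequence. Replace each set by $R'$ passes through its points, and run the algorithm of Fact 1.

For each set, select the configuration held during the first pass in which no server moves. It covers the set. If there is no such pass, select any covering configuration. Each such exception costs the algorithm at least $R'\varsigma$, while its total cost is bounded independently of $R'$. So the expected extra cost of exceptions vanishes as $R'\to\infty$.

Each copy now starts and ends in the initial configuration. Some copy has at most the average expected cost, and an online policy can imitate it by sampling the earlier copies privately. Let $R'\to\infty$, then $R\to\infty$, then $\varsigma\to0$. ∎

**Lemma 8.** *Let $|b_t(z)|\le\beta$, and let $\Lambda$ be valid in Lemma 7 for the bound $3NT\beta$. One can compute online shipments $\bar y\in[0,2\beta]$ whose residual demands $b'=b-c(\bar y)$ satisfy*
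$$\mathbb E\|\bar y\|+3\,\mathrm{on}(b')\le(1+2\varepsilon)\,\mathrm{on}(b)+6\delta.$$
*The computation uses $(\Lambda\varepsilon^{-1}\log(2NT\Delta\beta/\delta))^{O(1)}$ levels of nested simulation. Each level multiplies the running time by $O(T)$ and adds $\mathrm{poly}(N,T)$.*

*Proof.* On a sample path, let $f(y)$ be $\|y\|$ plus $3\Lambda$ times the hindsight cost of the demands $b-c(y)$. This function is convex. A change in $y$ can be undone by extra shipments. Hence $f$ has a subgradient $g$ with $|g_t(z,z')|\le G\,d(z,z')$, where $G=1+3\Lambda$. It is read from the dual of a minimum-cost flow problem.

Set $\alpha=\varepsilon/G^2$. Start from $y^0\equiv\zeta:=\delta/(TN^2\Delta)$, and update coordinatewise:
$$y^{r+1}_t=\min\{2\beta,\ y^r_t\,(1-\alpha\hat g^r_t/d)\}.$$
To obtain $\hat g^r_t$, draw one continuation of the history after step $t$, including fresh random bits for $y^0,\dots,y^r$. Run those iterates on it, and take the step-$t$ coordinates of the subgradient at $y^r$. This keeps $y^{r+1}$ online. It also makes $\hat g^r_t$ conditionally unbiased for the true subgradient $g^r_t$.

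Let $y^*$ be an online solution within $\delta$ of optimal. By Lemma 6, we may assume $y^*\le2\beta$. Define
$$\Psi_r=\mathbb E\sum d\,\big(y^*\ln(y^*/y^r)-y^*+y^r\big)\ge0.$$
Then $\Psi_0\le\mathbb E\|y^*\|\ln(2\beta/\zeta)+\delta$, and capping at $2\beta$ can only decrease $\Psi$. Using $-\ln(1-x)\le x+x^2$ for $|x|\le1/2$, unbiasedness, and convexity,
$$\Psi_{r+1}-\Psi_r\le\alpha\,\mathbb E\langle g^r,y^*-y^r\rangle+\alpha^2G^2\,\mathbb E\|y^*\|\le\alpha\big((1+\varepsilon)\mathbb E\|y^*\|-\mathbb Ef(y^r)\big).$$

Let $\bar y$ be the average of the first $\lceil\ln(2\beta/\zeta)/(\alpha\varepsilon)\rceil$ iterates. Telescoping gives $\mathbb Ef(\bar y)\le(1+2\varepsilon)\,\mathrm{on}(b)+3\delta$. Since $|b'|\le3NT\beta$, Lemma 7 finishes the proof. ∎

*Proof of Lemma 3.* Put $b_t(z)=\mathbf 1\{z=z_0\}-\mathbf 1\{z\in F_t\}$. Any policy gives a transport solution $c_t=\mathbf 1_{z_0}-\mathbf 1_{z_t}$ of the same cost. So $o_0:=\mathrm{on}(b)$ is at most the cost of any online policy, and at most $T\Delta$.

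Apply Lemma 8 to successive residuals, $J=\lceil\log_2(T\Delta/\delta)\rceil$ times. The demands stay bounded by $(3NT)^J$, so $\Lambda$ remains polylogarithmic. The residual optima satisfy $o_{j+1}\le o_j/2+2\delta$, and hence $o_J\le5\delta$.

Adding the $J$ inequalities of Lemma 8, and using $3\ge1+2\varepsilon$, bounds the expected cost of all shipments by $(1+2\varepsilon)o_0+6J\delta$. Serve the last residual by solving each step separately and undoing that solution at the next step. This costs at most $2To_J\le10T\delta$. Choose $\delta$ inverse polynomial in $T\Delta/\varepsilon$ so that $(6J+10T)\delta\le\varepsilon$. The total nesting depth is $(\varepsilon^{-1}\log(2NT\Delta))^{O(1)}$, which gives the stated running time.

Finally, apply Lemma 6 to the combined solution. Then $\mathbf 1_{z_0}-c_t$ is a probability distribution supported on $F_t$. Move $z_t$ according to an optimal coupling of consecutive distributions. The expected distance travelled is at most the shipping cost. ∎
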